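\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem*{Main}{Main Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem*{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\newtheorem{Rem}{Remark}
\newtheorem*{Ex}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\dN}{\mathsf N}
\newcommand{\dS}{\mathsf S}
\newcommand{\dE}{\mathsf E}
\newcommand{\dW}{\mathsf W}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Hyperbolicity of square complexes is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
No algorithm decides whether the fundamental group of a finite
nonpositively curved square complex is word hyperbolic, even if the group
is known not to contain $\Z^2$. Nor can one decide whether such a group
contains $\Z^2$. The same is true for closed aspherical $4$--manifolds.
\end{abstract}

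\maketitle

Swenson's criterion \cite{SWE} was intended as a step toward weak
hyperbolization: a $3$--manifold group which is cut up by surface subgroups
should be word hyperbolic unless it contains $\Z^2$. Geometrization has
since proved this, and has made the alternative decidable \cite{AFW}. Here
we show that there is no effective test for hyperbolicity in two
neighboring settings. The first is that of nonpositively curved square
complexes, whose groups are cut up by convex free subgroups. From a counter
machine we compute a complex whose group is hyperbolic if the machine
stops, contains $\Z^2$ if the machine accepts, and has neither property
otherwise. The second, treated at the end, is that of closed aspherical
$4$--manifolds.

For arbitrary presentations hyperbolicity is undecidable by the
Adian--Rabin theorem, but that rests on the word problem. The groups of our
complexes are CAT(0) and biautomatic \cite{NR}, with uniformly solvable
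word problem. Hyperbolicity can be confirmed when it holds \cite{PAP}, and
so can the presence of a flat torus, so a positive answer to Gromov's flat
closing question \cite[6.B$_3$]{GRO} would have given an algorithm.
Martelli \cite{MAR}, building on \cite{IMM}, answered that question in the
negative with a $4$--dimensional space. Bridson and Wilton \cite{BW} showed
that the existence of a proper finite cover is undecidable for
nonpositively curved square complexes. We know of no earlier proof that
hyperbolicity is undecidable for CAT(0) groups or for automatic groups.

Our result is the analogue of the theorems of Berger \cite{BER} and of
Gurevich and Koryakov \cite{GK} on Wang tiles. A tile set in which any two
adjacent sides determine the tile defines a nonpositively curved square
complex. Kari and Papasoglu \cite{KP} found an aperiodic set of this sort,
and Lukkarila \cite{LUK} showed that the tiling problem for such sets is
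undecidable. These results do not pass to the complex, because a flat may
fold and use mirror images of the tiles. Most of our work goes into
controlling the folds. The hierarchy of crosses we use comes from Robinson
\cite{ROB}. Counter machines were simulated by iterated automata, in a
different way, by Bartholdi and Mitrofanov \cite{BM}.

\begin{Def}
A square complex $X$ is {\em nonpositively curved} if no vertex link
contains a cycle of length less than $4$. A {\em plane} in $X$ is a locally
injective map from $\R^2$, with a square grid, which takes squares
isometrically onto squares of $X$. It is {\em periodic} if it is invariant
under a lattice of translations.
\end{Def}

\begin{Rem}\label{R:flat}
Let $X$ be finite, connected and nonpositively curved. Its universal cover
is CAT(0), and the flats in the cover are exactly the lifts of planes. So
$\pi_1(X)$ is hyperbolic if and only if $X$ has no plane, and $\pi_1(X)$
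contains $\Z^2$ if and only if $X$ has a periodic plane
\cite[III.H.1.5, II.7.1, II.4.14]{BH}.
\end{Rem}

\begin{Def}
A {\em machine} has finitely many states, two counters with nonnegative
integer values, and a set of {\em instructions} $\theta=(q,z,c,q')$. Here
$q$ and $q'$ are states, the {\em source} and {\em target}, and
$z\in\{0,1\}^2$, $c\in\{0,1,2\}^2$ satisfy $c_i\ge z_i$. The instruction
applies in state $q$ when the counters equal to zero are exactly those with
$z_i=1$. It adds $c_i-1$ to the $i$th counter and changes the state to
$q'$. There is at most one instruction for each $(q,z)$.

There are four distinct special states $q_0,\dots,q_3$. The machine starts
in $q_0$ with both counters zero. From $q_1$ it always goes to $q_2$, and
from $q_2$ or $q_3$ it always goes to $q_3$. No other instruction has
target $q_2$ or $q_3$. The machine {\em accepts} if it reaches $q_1$, and
{\em stops} if at some time no instruction applies. It cannot do both.
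\end{Def}

\begin{Rem}\label{R:minsky}
Machines with two counters simulate Turing machines \cite[Chapter 14]{MIN}.
Thus stopping is undecidable, even among machines which never accept, and
no recursive set contains all the stopping machines and none of the
accepting ones.
\end{Rem}

We first put the computation in a reversible form. Fix cosets $L_k$ of
$2^k\Z$ with $\Z=L_0\supset L_1\supset\cdots$ and $\bigcap L_k=\emptyset$,
for instance $L_k=\{x: 3x\equiv1 \bmod 2^k\}$. The {\em level} of $x\in\Z$
is the largest $k$ with $x\in L_k$. A {\em $k$--interval} is an interval
$[x-2^k,x+2^k]$ with $x$ of level $k$. Its ends are consecutive points of
$L_{k+1}$.

\begin{Def}
A {\em cascade} consists of a finite set $\Sigma$, an element $*\in\Sigma$,
a subset $\Sigma_0\subset\Sigma$, and a set $V\subset\Sigma^3$ in which each
triple $(l,m,r)$ is determined by $(l,m)$ and also by $(m,r)$. Elements of
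$\Sigma_0$, and triples with an entry in $\Sigma_0$, are {\em flagged}.

A {\em run} is a sequence of maps $s_k\colon L_{k+1}\to\Sigma$, $k\ge-1$,
with $s_{-1}\equiv *$, such that for each $x$ of level $k$
$$w(x)=\bigl(s_k(x-2^k),\,s_{k-1}(x),\,s_k(x+2^k)\bigr)\in V .$$
In a {\em run of depth $n$}, the maps are given only for $k\le n$ and on one
$n$--interval, and the condition is imposed at its interior integers. The
cascade is {\em quiet} if no flagged triple of $V$ has a middle entry which
is $*$ or occurs in a run of finite depth.
\end{Def}

\begin{Lem}\label{L:machine}
From a machine one can compute a cascade with these properties.
\begin{enumerate}
\item If the machine does not stop, there is a run. If it accepts, there is
a run in which all values of $s_k$ are flagged for $k\gg0$.
\item If the machine stops, there is no run of depth $n$ for $n\gg0$.
\item If the machine does not accept, the cascade is quiet.
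\end{enumerate}
\end{Lem}

\begin{proof}
All formulas and arguments about counters are to be read separately in each
of the two coordinates. Notice that dyadic rationals have residues mod $3$.
For $g\in\Z/12$ and $u\in\Z/3$, let $\langle g,u\rangle$ be the one of
$g-1,g,g+1$ which is congruent to $u$ mod $3$. Then
\begin{equation}\label{E:round}
\langle g+3,u\rangle=\langle g,u\rangle+3,\qquad
\langle g-1,g\rangle=\langle g,g\rangle .
\end{equation}

A {\em long symbol} is a tuple $\sigma=(\theta,\lambda,u,g)$, where
$\theta=(q,z,c,q')$ is an instruction, $\lambda,u\in(\Z/3)^2$,
$g\in(\Z/12)^2$, and $g_i$ is odd whenever $z_i=1$. A {\em short symbol} is
a tuple $(\theta,\lambda,g)$ with no condition on $g$. For long $\sigma$
put
$$g^-=g-z,\qquad g^+=g,\qquad
\sigma^\pm=(\theta,\lambda,\langle g^\pm,u\pm\lambda\rangle).$$
Let $\Sigma$ consist of $*$ and the long and short symbols. Flag those whose
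instruction has source $q_3$. Let $V$ consist of the triples
$(\sigma^-,m,\sigma)$ and $(\sigma,m,\sigma^+)$ which satisfy, with the
corresponding sign, one of the following.
\begin{itemize}
\item[(i)] $m=*$, $q=q_0$, $z=1$, $\lambda=1$ and $g\equiv u$ mod $3$.
\item[(ii)] $m=(\theta',\lambda',u',g')$ is long, the target of $\theta'$ is
$q$, and mod $3$ we have
$$\lambda\equiv2^{1-c'}\lambda',\qquad u\pm\lambda/2\equiv2^{-c'}u',\qquad
g^\pm\equiv\lfloor 2^{-c'}g'\rfloor ,$$
where $c'$ is the third entry of $\theta'$.
\end{itemize}
The last residue is well defined since $c'\le2$. Now $\sigma^\pm$ determines
$\theta$, $\lambda$ and $u$, and confines $g$ to three consecutive values.
Given $m$ we also know $g$ mod $3$. So $\sigma^\pm$ and $m$ determine
$\sigma$, and we have a cascade.

Let $a_k$ be the counter at time $k$. Call an affine function $\xi$
{\em $k$--adapted} if it has slope $2^{-k-1-a_k}$, is dyadic at integers,
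takes no integer value in the interior of a $k$--interval, and at each point
of level $k+1$ is an odd integer if $a_k=0$ and is not an integer if
$a_k>0$. Given just the first three conditions, $\lfloor\xi\rfloor$ has a
constant value $\nu(I)$ inside each $k$--interval $I$. If $I'$ follows $I$
and meets it at $y$, then $\nu(I')-\nu(I)$ is $1$ when $\xi(y)\in\Z$ and $0$
otherwise. So by \eqref{E:round},
\begin{equation}\label{E:carry}
\langle\nu(I),\xi(y)\rangle=\langle\nu(I'),\xi(y)\rangle .
\end{equation}

Suppose the machine executes $\theta_0,\theta_1,\dots$ without stopping, and
let $c_k$ be the third entry of $\theta_k$. Put $e_k=k+1+a_k$, so that
$e_{k+1}=e_k+c_k$. Choose $x_k\in3\Z\cap L_{e_k+2}$ and let
$\xi_k(x)=2^{-e_k}(x-x_k)$. This function is $k$--adapted, and
$\xi_{k+1}-2^{-c_k}\xi_k$ is a constant in $3\Z$. For $x$ of level $k+1$
put
\begin{equation}\label{E:long}
s_k(x)=\bigl(\theta_k,\,2^{-a_k},\,\xi_k(x),\,\lfloor\xi_k(x)\rfloor\bigr).
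\end{equation}
For this symbol $g^-$ and $g^+$ are the values of $\nu$ to the left and right
of $x$. For $y\in L_{k+2}$ let $s_k(y)$ be the short symbol with entries
$\theta_k$, $2^{-a_k}$ and \eqref{E:carry}. The triples $w(x)$ then satisfy
(i) at level $0$ and (ii) at higher levels. This proves (1).

Now take any run of depth $n$. For $0\le k\le n$ the values of $s_k$ differ
from $*$ and share one instruction, which we now call $\theta_k$. The target
of $\theta_{k-1}$ is the source of $\theta_k$. For $k<n$ the values of $s_k$
at points of level $k+1$ are middle entries, so they are long. We claim that
for $k\le n-2$ the machine executes $\theta_k$ at time $k$, and
\eqref{E:long} holds for some $\xi_k$ which is $k$--adapted on the domain of
the run.

For $k=0$ this follows from (i), since $\sigma^\pm$ has last entry $g\pm1$,
so that $g$ is odd and grows by $2$ from one long symbol to the next. Assume
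the claim for $k-1$ and let $\eta=2^{-c_{k-1}}\xi_{k-1}$. As $c_{k-1}\ge1$
when $a_{k-1}=0$, the function $\eta$ satisfies the first three conditions
for being $k$--adapted. Define $\nu$ using $\eta$. Each $k$--interval $I$
has a long symbol $(\theta_k,\lambda,u,g)$ at its end $x$ of level $k+1$.
Let $g(I)$ be $g^-$ or $g^+$ according as $I$ is left or right of $x$. By
(ii), $\lambda\equiv2^{-a_k}$, $u\equiv\eta(x)$ and $g(I)\equiv\nu(I)$ mod
$3$.

Let $I'$ follow $I$ and meet it at $y$. If $y$ has level $k+1$, then
$g(I')-g(I)=z$. Both $z$ and $\nu(I')-\nu(I)$ lie in $\{0,1\}$ and they agree
mod $3$, so they are equal. If $y$ has higher level, then
$\langle g(I),\eta(y)\rangle=\langle g(I'),\eta(y)\rangle$, both being the
last entry of $s_k(y)$. In either case, using \eqref{E:round} and
\eqref{E:carry} in the second, $g(I)-\nu(I)=g(I')-\nu(I')$ in $\Z/12$. Call
this constant $3j$ and put $\xi_k=\eta+3j$. Then \eqref{E:long} holds. At the
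points of level $k+1$, $\xi_k$ is an odd integer if $z=1$ and is not an
integer if $z=0$.

If $a_k=0$, then $\xi_k(I)$ has length $1$ and no interior integer, so its
ends are integers and $z=1$. If $a_k>0$, take two consecutive points of level
$k+1$, as we may since $k\le n-2$. The values of $\xi_k$ there differ by
$2^{1-a_k}\le1$ and cannot both be odd integers, so $z=0$. Thus $\theta_k$
is the instruction which applies at time $k$. This proves the claim, and
with it (2).

Finally suppose that a flagged triple has middle entry $m$. By (i),
$m\neq*$. If $m$ occurs in our run, with instruction $\theta_j$, then
$\theta_j$ has source $q_2$ or $q_3$. So $j\ge1$ and $\theta_{j-1}$ has
source $q_1$, $q_2$ or $q_3$. As $j-2\le n-2$, this source is the true state
at time $j-1$, and the machine accepts. This proves (3).
\end{proof}

We next spread a run over the plane. By {\em lines}, {\em edges} and
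{\em faces} we mean those of the unit grid on $\Z^2$. A line has the level
of its constant coordinate, and an edge has the level of its line.

\begin{Def}
A {\em $k$--cell} is a product of two $k$--intervals. It is a quarter of a
$(k+1)$--cell, its {\em parent}, and its corner at the center of the parent
is its {\em hub}. Its four {\em arms} point north, south, east and west, from
its center to the midpoints of its sides, which are their {\em tips}. Every
edge lies in exactly one arm. Each side of a $k$--cell lies in an arm of
level greater than $k$, called a {\em wall} of the cell.

A lattice point where the two lines have the same level is the center of a
cell, and is called a {\em node}. Any other lattice point is a
{\em crossing}. There the line of higher level is {\em upper}, the other is
{\em lower}, and the difference of the levels is the {\em gap}. A crossing is
interior to an arm of the upper line and is the tip of two arms of the lower
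line. The {\em kind} of a lattice point says whether it is a node, and if
not, which line is upper.
\end{Def}

Join each arm to the wall at its tip. Since the level increases, the
resulting graph is a forest. So we can give each arm a {\em phase} in $\Z/3$
which exceeds by one the phase of the wall at its tip.

\begin{Def}
The {\em mark} of an arm is its direction together with its phase. The
{\em class} of a $k$--cell records the marks of its four walls, which corner
is its hub, its center mod $3$, and $k$ mod $2$. The {\em class} of an arm is
its direction together with the class of its cell. An edge has the mark and
class of its arm.
\end{Def}

The class of an arm determines its mark. It also determines whether the gap
at its tip is $1$, since this happens exactly when the side containing the
tip contains the hub.

\begin{Lem}\label{L:det}
Consider the two edges bounding a given quadrant at a lattice point $p$.
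Their marks determine the kind of $p$. Their classes determine the classes
of the other two edges at $p$.
\end{Lem}

\begin{proof}
At a node both edges point away from $p$. At a crossing the lower edge points
toward $p$. If both do, the lower one is that whose phase exceeds the other
by one. This proves the first statement.

The second is clear at a node. By symmetry assume that the horizontal line is
lower, and that we know the classes of the east arm of a cell $Q$ and of its
east wall $\tau$. We must find the class of the next cell $Q'$ to the east.
Its hub is the mirror image of that of $Q$ and its center is shifted by
$2^{k+1}$, so only the marks of its walls are in question.

If the gap is $1$, then $\tau$ is an arm of the common parent of $Q$ and $Q'$.
Each wall of $Q'$ is an arm or a wall of this parent, so its mark is
determined by the class of $\tau$.

Otherwise $\tau$ is also the west wall of the parent $P'$ of $Q'$. By symmetry
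let $Q'$ be the northwest quarter of $P'$. Its walls are $\tau$, the west arm
of $P'$, the north wall $\rho'$ of $P'$, and the north arm of $P'$. The two
arms have their tips on $\tau$ and $\rho'$, so it suffices to find the mark of
$\rho'$. At the northeast corner $v$ of $Q$, the south edge lies in $\tau$,
the west edge in the north wall $\rho$ of $Q$, and the east edge in $\rho'$.
We know the marks of $\tau$ and $\rho$, hence the kind of $v$. If $v$ is a
node, $\rho'$ is the east arm of the cell of $\tau$. If the horizontal line is
upper at $v$, then $\rho'=\rho$. If it is lower, then $\rho'$ points west and
has its tip on $\tau$.
\end{proof}

From now on fix a cascade with $V\ne\emptyset$. A run puts a {\em symbol} on
every arm and its edges. A vertical arm with abscissa $x$ carries the triple
$w(x)$. A horizontal arm of level $k$ whose tip has abscissa $x$ carries
$s_k(x)$. We cannot compute which configurations occur in runs, so we allow
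all which look right locally.

\begin{Def}
A {\em decorated class} is the class of an arm together with a symbol, taken
from $V$ if the arm is vertical and from $\Sigma$ if it is horizontal. An
{\em edge type} is a decorated class together with the position mod $2$ of an
edge of that class. A {\em tile} is a list of four edge types, indexed by the
directions $\dN,\dS,\dE,\dW$, whose classes and positions are those of the
edges at some lattice point $p$, and whose symbols satisfy:
\begin{itemize}
\item[(T1)] $\dN$ and $\dS$ carry the same triple $(l,m,r)$, and $m=*$ if the
vertical line has level $0$.
\item[(T2)] At a node, $\dW$ carries $l$ and $\dE$ carries $r$.
\item[(T3)] At a crossing, $\dW$ and $\dE$ carry the same symbol. It is $m$ if
the horizontal line is lower and the gap is $1$.
\end{itemize}
\end{Def}

A tile determines the kind of $p$, which lines have level $0$, whether the
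gap is $1$, and $p$ mod $6$. By Lemma \ref{L:det} and (T1)--(T3), {\em two
adjacent edge types determine the tile}. A run gives a tile at every lattice
point.

We will make each arm announce the wall at its tip. The announcement cannot
be put into the edge type, since it would then have to be announced in turn.
We put it into a height function on the faces, with values in a finite group.

\begin{Def}
A {\em $k$--block} is the union of the four $k$--cells around a point
$(x_0,y_0)$ of $L_{k+2}\times L_{k+2}$. For each $k$ these blocks tile the
plane. The {\em shape} of a block lists the classes of the walls of each of
its four cells. In a run, the {\em label} of the block consists of its shape,
the triple $w(x_0)$, the symbols on the two horizontal edges at its center,
and $s_{k+1}(x_0)$. Let $\Lambda$ be the finite set
$\{\text{shapes}\}\times V\times\Sigma^3$ of formal labels.
\end{Def}

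An edge of level $k$ lies in one $k$--block, its {\em own} block. If $k>0$ it
also lies between two $(k-1)$--blocks. These are centered at the two ends of
the side of its cell which contains the tip of its arm.

\begin{Lem}\label{L:label}
There are rules, computable from the cascade and valid in every run, which
take the type of an edge $e$ of level $k$ and the label of its own block, and
return
\begin{enumerate}
\item the decorated class of the wall at the tip of the arm of $e$;
\item if $k>0$, the labels of the $(k-1)$--blocks on the two sides of $e$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $e$ lie in an arm of the cell $Q$, let $(x_0,y_0)$ be the center of its
own block, and let $v=(x_1,y_1)$ be an end of the side of $Q$ containing the
tip. The class of $Q$ locates $Q$ in the block, so the shape gives the
classes of the two walls of $Q$ at $v$. By Lemma \ref{L:det} we get the
classes of all four edges at $v$. Applying Lemma \ref{L:det} at the midpoints
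of the sides ending at $v$, we get in turn the classes of the four $k$--cells
around $v$. Each wall of a $(k-1)$--cell at $v$ is an arm of one of these
cells or contains an edge at $v$. So we know the shape of the $(k-1)$--block
centered at $v$. All of this is a finite table which does not depend on the
cascade.

The symbol $s_k(x_1)$ is the symbol of $e$ if $e$ is horizontal, and is an
entry of it if $e$ is vertical. If $x_1=x_0$, then $w(x_1)$ is part of the
label. If not, $x_1$ has level $k+1$, and $w(x_1)$ has middle entry
$s_k(x_1)$ and entry $s_{k+1}(x_0)$ on the side of $x_0$. These determine it,
by the definition of a cascade.

It remains to find the horizontal symbols at $v$. If $y_1=y_0$, each
horizontal edge at $v$ shares an arm with a known horizontal edge at the
center of the block. If $y_1\ne y_0$ and $x_1=x_0$, both carry $s_{k+1}(x_0)$.
Otherwise $v$ is a node, and they are entries of $w(x_1)$. This gives (2). It
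also gives (1), since the wall contains an edge at $v$.
\end{proof}

We extend these rules to all edge types and all $\Theta\in\Lambda$, by
returning a fixed value whenever the procedure fails.

Let $B$ be the vector space over $\Z/2$ with basis $\Lambda$. An element of $B$
is {\em even} or {\em odd} according to the number of basis vectors in it. In
the wreath product $B\wr B$ let $B'$ be the copy of $B$ at the coordinate $0$
of the base, and let $B''$ be the top group. Then
\begin{equation}\label{E:wreath}
B'\cap B''=1,\qquad a_1a_2a_3a_4\ne1\quad\text{for nontrivial }
a_1,a_3\in B',\ a_2,a_4\in B''.
\end{equation}
Indeed if the product lies in the base, then it is nontrivial at the
coordinate $0$. In $D=(B\wr B)^2$ put
$$B^{00}=B'\times1,\quad B^{11}=B''\times1,\quad
B^{01}=1\times B',\quad B^{10}=1\times B''.$$
Two of these subgroups whose indices differ in exactly one place lie in
different factors.

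The {\em color} of a $k$--block is its center mod $3$ together with $k$ mod $2$.
Let $F_0=\prod_\chi D_\chi$ be a product of copies of $D$, one for each of the
$18$ colors. For $\eps\in\{0,1\}^2$ let $b^\eps_\chi\colon B\to F_0$ be the
isomorphism onto the subgroup $B^\eps$ of $D_\chi$.

A $k$--block is crossed by two vertical and two horizontal lines of level $k$.
For a face $f$ in the block, let the first index of $\eps_k(f)$ be $1$ if $f$
lies between the vertical pair and $0$ if not. Define the second index
likewise from the horizontal pair. Thus $\eps_k$ takes its four values on the
four quarters of each $k$--cell. Given a run, put
$$H_k(f)=b^{\eps_k(f)}_\chi(\Theta),$$
where $\chi$ and $\Theta$ are the color and label of the $k$--block containing
$f$. This changes only across lines of levels $k$ and $k+1$. The {\em jump}
of an edge of level $k$ between faces $f$ and $f'$ is
$$H_k(f)\,H_k(f')\,H_{k-1}(f)\,H_{k-1}(f'),$$
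the last two factors being omitted when $k=0$. The first two factors have the
{\em own color} of the edge, and their indices $\eps,\eps'$ differ in one
place. The colors of the last two differ from this and from each other.

All of these colors and indices are determined by the type of the edge and,
if $k>0$, the half of its arm in which it lies. Fix a type and a half. By
Lemma \ref{L:label} the jump is a function $\gamma(\Theta)$ of the label of the
own block, and the extended rules define $\gamma(\Theta)$ for all
$\Theta\in\Lambda$. These elements lie in a product of commuting copies of
$B$, so $\gamma$ extends to a homomorphism $\gamma\colon B\to F_0$. Its
component in the own color $\chi$ is
\begin{equation}\label{E:own}
a\longmapsto b^\eps_\chi(a)\,b^{\eps'}_\chi(a),
\end{equation}
which is injective.

Finally let $F_1$ be the vector space over $\Z/2$ with a basis element
$\zeta(\kappa,\kappa')$ for each pair of decorated classes, and let
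$F=F_0\times F_1$. The factor $F_1$ serves only to produce a torus when the
machine accepts.

\begin{Def}
Let $t$ be a tile, at a lattice point $p$, and let $i$ be one of the four
directions. We define subsets
$$A(t,i)=A_0\times Y,\qquad C(t,i)=C_0\times Y$$
of $F_0\times F_1$.

Suppose the edge $i$ is upper and the gap is at least $2$. If the edge is
vertical, $A_0=C_0$ is the product of the $D_\chi$ for which the abscissa of
$\chi$ differs mod $3$ from that of $p$. If it is horizontal, use ordinates.

In all other cases $p$ is an end or the midpoint of the arm, and $t$
determines the half, hence a homomorphism $\gamma_i$. If the edge is lower,
let $\Lambda(t,i)$ be the set of $\Theta$ for which rule (1) returns the
decorated class of the upper line of $t$. Otherwise let $\Lambda(t,i)=\Lambda$.
Let $A_0$ and $C_0$ be the images under $\gamma_i$ of the even and the odd
elements of the span of $\Lambda(t,i)$.

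If the symbol of the edge is not flagged, $Y$ is trivial. If it is flagged,
$Y$ is spanned by the $\zeta(\kappa,\kappa')$ where $\kappa$ is the decorated
class of the edge. Here $\kappa'$ must be the decorated class of the upper
line if the edge is lower, and is arbitrary otherwise.
\end{Def}

In each case $A=A(t,i)$ is a subgroup, and $C=C(t,i)$ satisfies $C^{-1}=C$,
$AC=CA=C$ and $CC\subset A$.

\begin{Def}
The complex $X$ has a square $(t,q,h)$ for each tile $t$, each quadrant $q$ and
each {\em height} $h\in F$. The square is a copy of the quadrant $q$ of
$p+[-\frac12,\frac12]^2$, and so has a well defined map to the torus
$\R^2/2\Z^2$. Its two {\em inner} sides run from $p$ along two edges of the
tile. Its two {\em outer} sides run from the midpoints of those edges to the
center of a face. We glue sides as follows, compatibly with the maps to the
torus.
\begin{itemize}
\item The inner sides of $(t,q,h)$ and $(t,q',h')$ in direction $i$ are glued
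if $q=q'$ and $h^{-1}h'\in A(t,i)$, or if $q\ne q'$ and $h^{-1}h'\in C(t,i)$.
\item Two outer sides are glued if they start from edges of the same type,
leave those edges in the same direction, and belong to squares of the same
height.
\end{itemize}
\end{Def}

Both rules are equivalence relations. The complex $X$ is finite and can be
computed from the cascade.

\begin{Lem}\label{L:npc}
The complex $X$ is nonpositively curved. Moreover:
\begin{enumerate}
\item If distinct tiles $t,t'$ have the same edge type in direction $i$, and
this edge is lower in both, then $A(t,i)\cap A(t',i)=1$ and
$C(t,i)\cap C(t',i)=\emptyset$.
\item If $t$ is a node with no flagged symbol, then every embedded $4$--cycle
in the link at a center of $t$ uses all four quadrants.
\end{enumerate}
\end{Lem}

\begin{proof}
Links are bipartite, so we must show that two adjacent sides determine a
square. Two outer sides determine $q$, $h$ and two adjacent edge types, hence
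$t$. An inner side determines $t$ and a direction, and the adjacent outer side
then determines $q$ and $h$. Two inner sides determine $t$ and $q$. They
determine $h$ provided that $A(t,i)\cap A(t,j)=1$ for perpendicular $i$ and
$j$. The two groups $Y$ are spanned by disjoint sets of basis elements, so we
need only look in $F_0$.

At a node the four edges have the same own color $\chi$. Name the four
subgroups $B^\eps$ of $D_\chi$ by the corresponding quadrants, and project to
the factor $B\wr B$ containing $B^{\dN\dE}$ and $B^{\dS\dW}$. By
\eqref{E:own},
\begin{equation}\label{E:node}
\gamma_\dN,\gamma_\dE\ \text{become isomorphisms onto } B^{\dN\dE},\qquad
\gamma_\dS,\gamma_\dW\ \text{onto } B^{\dS\dW}.
\end{equation}
This settles the pairs $\dN,\dW$ and $\dS,\dE$. The other factor settles the
other two pairs.

At a crossing, suppose by symmetry that the upper line is vertical, with
abscissa $x$, and let the lower line have level $k$. The $(k-1)$--blocks beside
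a lower edge are centered on the upper line. So is its own block if the gap
is at least $2$, and then the two groups involve disjoint sets of colors. If
the gap is $1$, the own block of the upper edge has level $k+1$ and is centered
at abscissa $x\pm2^{k+1}\not\equiv x$ mod $3$. Its color is therefore not one
of the colors of the lower edge. Projection to this color kills the lower
group and is injective on the upper one. Thus $X$ is nonpositively curved.

In (1) the upper lines of $t$ and $t'$ have different decorated classes, since
two adjacent edge types determine a tile. So $\Lambda(t,i)$ and $\Lambda(t',i)$
are disjoint, and the two groups $Y$ meet trivially. The injective
homomorphism $\gamma_i$ is the same for both tiles, and (1) follows.

In (2) we have four distinct squares, with consecutive ones sharing inner
sides in directions $i_1,\dots,i_4$, alternately vertical and horizontal.
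Comparing heights,
$$\gamma_{i_1}(a_1)\,\gamma_{i_2}(a_2)\,\gamma_{i_3}(a_3)\,\gamma_{i_4}(a_4)=1 .$$
Each $a_j$ is nonzero, since it is odd if the quadrant changes, and the height
changes if the quadrant does not. If some quadrant is missed, then by symmetry
we may assume $i_2=i_4=\dW$ and $i_1=\dN$. Apply \eqref{E:node}. If $i_3=\dS$
we contradict the first part of \eqref{E:wreath}, and if $i_3=\dN$ we
contradict the second.
\end{proof}

\begin{Lem}\label{L:exist}
If there is a run, then $X$ has a plane. If there is a run in which all values
of $s_k$ are flagged for $k\gg0$, then $X$ has a periodic plane.
\end{Lem}

\begin{proof}
We first show that the product of the four jumps around a lattice point $p$ is
trivial. Let the lines at $p$ have levels $n\ge k$. Only the $H_j$ with
$j\in\{n,n-1,k,k-1\}$ are involved. For two such levels $j>j'$, blocks at $p$
of levels $j$ and $j'$ have different colors. This is clear if $j=j'+1$.
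Otherwise $j\ge n-1$ and $j'\le n-2$, so the $j'$--blocks are centered on the
upper line and the $j$--blocks at distance $2^n$ from it. Hence the product
can be computed one level at a time, and at each level it telescopes.

So there is a function $h$ from faces to $F_0$ such that $h(f)^{-1}h(f')$ is
the jump whenever $f$ and $f'$ are adjacent. Let $t(p)$ be the tile of the run
at $p$. The jump of the edge in direction $i$ lies in $C(t(p),i)$. For an upper
edge with gap at least $2$, this is because its blocks are centered at
distance $2^n$ from its line. For the other edges it is Lemma \ref{L:label}.
Send the quarter of a face $f$ lying in the quadrant $q$ at $p$ to the square
$(t(p),q,h(f))$. This defines a map $\R^2\to X$. It is locally injective
because its composite with the map to the torus is a covering.

For the second statement choose a cell $Q$ whose four walls carry flagged
symbols. To each wall assign $\zeta(\kappa,\kappa')$, where $\kappa$ is its
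decorated class and $\kappa'$ is that of the wall at its tip. This element is
central, and lies in $A(t(p),i)$ whenever the edge $i$ at $p$ lies in the wall.
Let $\omega$ be the homomorphism to $F_1$, from the group generated by the
reflections in the sides of $Q$, which sends each reflection to the element of
its wall. Map each translate $rQ$ to $X$ by first applying $r^{-1}$, and then
the map above with all heights multiplied by $\omega(r)$. These maps agree
along the sides. Squares sharing a side have different images, and links have
no cycles of length less than $4$, so we get a plane. It is invariant under
$\ker\omega$, so it is periodic.
\end{proof}

Now let $\phi$ be any plane in $X$. In suitable coordinates its composite with
the map to the torus is $(x,y)\mapsto(\alpha(x),\beta(y))$, where $\alpha$ and
$\beta$ take integers to integers mod $2$, and are isometric between
consecutive points of $\frac12\Z$. A vertical or horizontal straight line at
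which $\alpha$ or $\beta$ reverses direction is a {\em fold}. The four squares
at a lattice point share inner sides, so they belong to one tile. We apply the
words node, upper and lower to the domain of $\phi$ according to these tiles.

\begin{Lem}\label{L:mid}
No fold of $\phi$ bisects an edge.
\end{Lem}

\begin{proof}
Suppose a fold bisects the edge $e$. The tiles $t,t'$ at its ends see $e$ in the
same direction $i$ and give it the same type. On one side of $e$ we have squares
$(t,q,h)$ and $(t',q,h)$, so $t\ne t'$ by local injectivity. On the other side we
have $(t,q',h')$ and $(t',q',h')$. Thus $h^{-1}h'$ lies in $C(t,i)\cap C(t',i)$
or is a nontrivial element of $A(t,i)\cap A(t',i)$. By Lemma \ref{L:npc}(1), $e$
is not lower at both ends. Nor is $e$ lower at one end with a node at the other,
since lower arms point toward the center of a tile and the arms of a node point
away.

A node is determined by the type of a vertical edge. A node of level $0$ is also
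determined by the type of a horizontal edge, since its triple has middle entry
$*$. So there are two possibilities:
\begin{itemize}
\item[(a)] $e$ is upper at one or both of its ends;
\item[(b)] $e$ is horizontal, its type is not of level $0$, and both ends are nodes.
\end{itemize}
In particular the type of $e$ is never of level $0$.

Say the fold is vertical. It bisects an edge of every horizontal line, so
$\beta$ is constant on $\Z$. Hence there are also horizontal folds bisecting
edges. The same holds with the directions exchanged, so in any case there is a
face all four of whose edges are bisected by folds.

If one of its horizontal edges satisfies (b), then both vertical edges are upper
at their other ends. The opposite horizontal edge is then lower at both ends,
which is impossible. So all four edges satisfy (a). At each corner at most one
edge is upper, so each edge is upper at one end and lower at the other. Going
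around the face, the phase then increases by one four times. This is impossible
in $\Z/3$.
\end{proof}

Thus every fold is a line of the unit grid, and every edge of the domain has a
type. At a lattice point on a fold, the two edges perpendicular to the fold
correspond to the same edge of the tile.

\begin{Lem}\label{L:rigid}
If the cascade is quiet and $\phi$ is a plane in $X$, then there are runs of
every finite depth, and $\phi$ is not periodic.
\end{Lem}

\begin{proof}
We construct nested cosets $M_k$ and $M'_k$ of $2^k\Z$, which play the role of
$L_k$ for the vertical and the horizontal lines of the domain. Levels and cells
in the domain will refer to these cosets. At stage $k$ they are chosen up to
index $k+1$, and we require:
\begin{itemize}
\item[(a)] The tile at each lattice point on a line of level at most $k$ has the
kind predicted by the levels.
\item[(b)] No line of level less than $k$ is a fold.
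\item[(c)] For $j<k$, the class at the center of a $j$--cell names as its hub the
center of the $(j+1)$--cell containing it.
\end{itemize}
In (c), the directions in a cell with no interior fold are those given by
$\alpha$ and $\beta$. By Lemma \ref{L:mid} the parities of $\alpha$ and $\beta$
alternate on $\Z$. Stage $0$ follows on letting $M_1$ and $M_1'$ be the sets
where they have the parity of $L_1$. Assume stage $k$.

By (T1) each vertical line carries a single triple. The symbol on a horizontal
line changes only at nodes. If $k>0$, take a $(k-1)$--cell, and read off $s_j$
along one of its horizontal lines of level $j$, for each $j<k$. By (c), the tile
where a line of level $j$ meets one of level $j+1$ has gap $1$. So (T1)--(T3)
show that we have a run of depth $k-1$. They also show that the triple on the
vertical side of level $k$ has its middle entry in this run. If $k=0$, the
triples of level $k$ have middle entry $*$. As the cascade is quiet, no node of
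level $k$ has a flagged symbol. Every line of level $k$ contains such nodes, so
by Lemma \ref{L:npc}(2) none of these lines is a fold.

Now let $Q$ be a $k$--cell of the domain. It has no interior fold, and the node
at its center gives the class of some cell $Q_0$ of the original hierarchy. By
(a), each arm and each side of $Q$ is upper at all its interior lattice points,
so it has constant class. Each arm is lower at its tip. So the sides of $Q$ have
the marks of the walls of $Q_0$, and by Lemma \ref{L:det} the corners of $Q$ have
the same kinds as those of $Q_0$. In particular the corner named as the hub is a
node, and the two sides through it are lower at their other ends.

The hubs of two adjacent $k$--cells are mirror images in their common side. If
the side is not a fold, this is read from the tile at its midpoint, since it is
true in the original hierarchy. If the side is a fold, the two cells have the
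same class and mirrored directions. Hence the set of hubs is a product of two
cosets of $2^{k+2}\Z$. Let $M_{k+2}$ and $M'_{k+2}$ be their complements in
$M_{k+1}$ and $M'_{k+1}$. The previous paragraph gives (a) for the lines of level
$k+1$, and (c) holds by construction. This completes stage $k+1$.

We have found runs of every depth along the way. If $\phi$ were periodic, it would
have a period $(n,0)$ with $n$ a positive integer. The nodes on a horizontal line
of level $k$ form a coset of $2^{k+1}\Z$, so $2^{k+1}$ would divide $n$ for every
$k$.
\end{proof}

\begin{Main}
There is an algorithm which takes a machine and produces a finite connected
nonpositively curved square complex, whose fundamental group $G$ satisfies the
following.
\begin{enumerate}
\item If the machine stops, $G$ is word hyperbolic.
\item If the machine accepts, $G$ contains $\Z^2$.
\item Otherwise $G$ is not word hyperbolic and does not contain $\Z^2$.
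\end{enumerate}
\end{Main}

\begin{proof}
Take the cascade of Lemma \ref{L:machine} and build $X$. It is nonpositively
curved by Lemma \ref{L:npc}. Wedge its components together at vertices. This
creates no new cycles in links and no new planes.

If the machine stops, the cascade is quiet and the depths of runs are bounded, so
there is no plane by Lemma \ref{L:rigid}. If it accepts, there is a periodic
plane by Lemma \ref{L:exist}. In the remaining case the cascade is quiet and has
a run. So there is a plane by Lemma \ref{L:exist}, and no periodic plane by Lemma
\ref{L:rigid}. Now apply Remark \ref{R:flat}.
\end{proof}

\begin{Cor}
For finite connected nonpositively curved square complexes:
\begin{enumerate}
\item Hyperbolicity of the fundamental group is undecidable, even if the group is
known not to contain $\Z^2$.
\item No recursive set of complexes contains all those with hyperbolic group and
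none whose group contains $\Z^2$. In particular, containing $\Z^2$ is undecidable.
\item When the group is hyperbolic, the hyperbolicity constant of the universal
cover, with unit squares, is not bounded by any computable function of the number
of cells.
\end{enumerate}
\end{Cor}

\begin{proof}
The first two statements follow from the Main Theorem and Remark \ref{R:minsky}.
A bound on the hyperbolicity constant bounds the size of a flat square in the
universal cover. Given such a bound, we could decide hyperbolicity by checking
whether one larger square grid immerses in the complex. This contradicts (1).
\end{proof}

We finish by showing that the effective hyperbolization available in dimension
three has no counterpart in dimension four.

\begin{Ex}
Let $X$ be a complex given by the Main Theorem and let $G=\pi_1(X)$. Thicken $X$
to a compact PL $4$--manifold $N\simeq X$, with one handle for each cell. By
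Przytycki and \'Swi\c atkowski \cite{PS}, every $3$--dimensional simplicial complex
has an explicit flag subdivision in which every $4$--cycle has a diagonal.
Triangulate $\partial N$ in this way, with vertex set $S$. The reflection trick of
Davis \cite[Section 11.1]{DAV} glues $2^{|S|}$ copies of $N$ into a closed
aspherical $4$--manifold $M$. All of these steps are effective.

Let $T$ be the lifted triangulation of the boundary of the universal cover of $N$.
It is locally finite and flag, and its $4$--cycles have diagonals. Let $W$ be the
right-angled Coxeter group of $T$. Then $\pi_1(M)$ has finite index in
$\Gamma=W\rtimes G$.

The group $\Gamma$ acts on the Cayley graph of $W$ with finitely many orbits of
edges, finite edge stabilizers, and vertex stabilizers conjugate to $G$. This graph
is the $1$--skeleton of a CAT(0) cube complex with links $T$. By Gromov's no-square
criterion \cite[Appendix I]{DAV} the complex carries a CAT($-1$) metric, so the
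graph is hyperbolic. An embedded circuit of length $n$ bounds a disk made of at
most $n^2$ squares, and each edge lies in finitely many squares. So each edge lies
in finitely many circuits of length $n$. This is Bowditch's definition \cite{BOW}
of $\Gamma$ being hyperbolic relative to $G$.

It follows that $\Gamma$ is hyperbolic if $G$ is, and that every $\Z^2$ in $\Gamma$
is conjugate into $G$ \cite{OSI}. Conversely $G$ is a retract of $\Gamma$, so it is
hyperbolic if $\Gamma$ is. Thus $\pi_1(M)$ satisfies the three statements of the
Main Theorem, and parts (1) and (2) of the Corollary hold for triangulated closed
aspherical $4$--manifolds.
\end{Ex}

\end{document}
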